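\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\OO}{\mathcal{O}_K}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KR}{K_{\mathbb{R}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Zpp}{\mathbb{Z}/p^2\mathbb{Z}}

\begin{document}
\title{On the 2-torsion in class groups of number fields of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao, and later Bonolis, bounded the size $h_2(K)$ of the $2$-torsion in the class group of a number field of degree $n$ by a power of the absolute discriminant $D_K$ below $\frac12$. Their savings tend to zero as $n$ grows, and their constants depend on $n$. We remove both dependences: there is an absolute $\delta>0$ such that $h_2(K)\leq D_K^{1/2-\delta}$ for every number field $K$. We also prove that $h_2(K)\leq D_K^{1/3+\varepsilon}$, whatever the degree, once the root discriminant is large in terms of $\varepsilon$.
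\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field of degree $n$ and absolute discriminant $D_K$, and write $h_2(K)=\#\Cl(K)[2]$. Landau's estimate for the class number shows that
\[
h_2(K)=O_n\bigl(D_K^{1/2}(\log D_K)^{n-1}\bigr),
\]
while one expects that
\begin{equation}\label{eq:conj}
h_2(K)=O_{n,\varepsilon}(D_K^{\varepsilon})
\end{equation}
for all $\varepsilon>0$. The first power saving in every degree is due to Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ20}, who obtained the exponent $\frac12-\frac1{2n}+\varepsilon$ for $n\geq5$. Bonolis \cite[Theorem 1.1]{Bon25} sharpened this to
\begin{equation}\label{eq:bonolis}
h_2(K)=O_{n,\varepsilon}\bigl(D_K^{\frac12-\frac1{2n}-\delta_K+\varepsilon}\bigr),\qquad \delta_K\geq\frac1{28n}-\frac3{28n(n-1)}.
\end{equation}

These are statements about a fixed degree, and they give no information about a family in which the degree grows, such as a class field tower. In \cite[Section 7]{BSTTTZ20} it is suggested that $h_2(K)$ should be bounded by the square root of the discriminant regardless of the degree, and this is left open. We prove it with a power saving.

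\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that every number field $K$ satisfies
\[
h_2(K)\leq D_K^{\frac12-\delta}.
\]
Moreover, for every $\varepsilon>0$ there is a constant $C_\varepsilon$, depending on $\varepsilon$ alone, such that every number field $K$, of any degree $n$, satisfies
\[
h_2(K)\leq C_\varepsilon^{\,n}D_K^{\frac13+\varepsilon}.
\]
\end{thm}

The exponents in \cite{Bon25} are all at least $\frac12-\frac2{3n}\geq\frac{11}{30}$, so Theorem \ref{thm:main} improves \eqref{eq:bonolis} for every $n\geq5$. Our aim is uniformity, and we have not tried to optimize the exponent for fixed $n$. The constants $\delta$ and $C_\varepsilon$ are effective, but we have not computed them.

Apart from the value of $\delta$, the first bound is best possible: the conjecture \eqref{eq:conj} becomes false if its constant is required to be independent of $n$ (Remark \ref{rem:sharp}). A plausible uniform version of \eqref{eq:conj} is $h_2(K)\leq C_\varepsilon^nD_K^{\varepsilon}$, which we do not reach.

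The proof uses the recent zero-free half-plane for Dedekind zeta functions, stated below as Theorem \ref{thm:qrh}. It serves only to supply prime ideals of small norm.

\section{Outline of the proof}
All implied constants are absolute unless a subscript says otherwise. Let $(r_1,r_2)$ be the signature of $K$, let $\mathfrak d$ be its different, and put
\[
g=\tfrac12\log D_K,\qquad \rd_K=D_K^{1/n}.
\]
An element $x$ of $\KR=K\otimes\mathbb R$ has a coordinate $x_\sigma$ for each of the $n$ embeddings $\sigma:K\to\mathbb C$. We set $\|x\|^2=\sum_\sigma|x_\sigma|^2$ and $N(x)=\prod_\sigma|x_\sigma|$. The associated volume $dx$ is Lebesgue measure at a real place and twice Lebesgue measure at a complex place.

A \emph{lattice} will mean a set $\Lambda=xI$, with $x\in\KR^\times$ and $I$ a nonzero fractional ideal. We define
\[
\deg\Lambda=-\log\bigl(N(x)NI\bigr),\qquad \Lambda^*=x^{-1}\mathfrak d^{-1}I^{-1},
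\]
so that $\deg\Lambda^*=2g-\deg\Lambda$. Following van der Geer and Schoof \cite{GS00}, we measure the number of small vectors of $\Lambda$ by
\[
\theta(\Lambda)=\sum_{v\in\Lambda}e^{-\pi\|v\|^2},\qquad \ell(\Lambda)=\log\theta(\Lambda)\geq0.
\]
The covolume of $\Lambda$ is $e^{g-\deg\Lambda}$, and its Euclidean dual is the complex conjugate of $\Lambda^*$. Poisson summation therefore gives the Riemann--Roch formula
\begin{equation}\label{eq:RR}
\ell(\Lambda)-\ell(\Lambda^*)=\deg\Lambda-g.
\end{equation}

As in \cite{BSTTTZ20} and \cite{Bon25}, we detect $2$-torsion through small elements that generate the square of an ideal. Those papers count such elements in a reduced basis, by their norms. We use \eqref{eq:RR} instead, since it is exact in every dimension. We also need the following theorem of Cureton and Thorner \cite[Theorem 1.1]{CT26}, which builds on \cite{Ope26}. A wider half-plane is given by Liu \cite{Liu26}; any half-plane $\Re s>1-\eta$ with $\eta>0$ absolute would suffice here.

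\begin{thm}[Cureton--Thorner]\label{thm:qrh}
For every number field $K$, the function $\zeta_K(s)$ has no zero with $\Re s>\frac{31}{32}$.
\end{thm}

The argument splits according to the size of $\rd_K$.

\subsection{The case of bounded root discriminant}
Here $n$ is comparable to $\log D_K$, so a saving that is exponential in $n$ is a power saving. The next bound does not use Theorem \ref{thm:qrh}.

\begin{thm}\label{thm:small}
Every number field $K$ of degree $n\geq2$ satisfies
\[
h_2(K)\leq 3.4\cdot2^{-r_1-r_2}D_K^{1/2}\qquad\text{and}\qquad h_2(K)\leq0.85^{\,n/4}D_K^{1/2}.
\]
\end{thm}

\subsection{The case of large root discriminant}
Now a loss of $e^{O(n)}$ is harmless. Losses such as $n^{n}$ or $(\log D_K)^n$ are not, because $\rd_K$ may be a large constant while $n$ tends to infinity.

\begin{thm}\label{thm:large}
There is an absolute constant $R_0$ such that every number field $K$ with $\rd_K\geq R_0$ satisfies
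\[
h_2(K)\leq D_K^{\frac13+(\log\rd_K)^{-1/6}}.
\]
\end{thm}

These two results imply Theorem \ref{thm:main}. We may assume that $K\neq\mathbb Q$. Put $R_\varepsilon=\max\{R_0,\exp(\varepsilon^{-6})\}$. If $\rd_K\geq R_\varepsilon$, then $h_2(K)\leq D_K^{1/3+\varepsilon}$. If $\rd_K<R_\varepsilon$, then Theorem \ref{thm:small} gives both
\[
h_2(K)\leq R_\varepsilon^{n/2}\qquad\text{and}\qquad h_2(K)\leq D_K^{\frac12-\eta_\varepsilon},\quad\text{where }\eta_\varepsilon=\frac{\log(1/0.85)}{4\log R_\varepsilon}.
\]
So we can take $C_\varepsilon=R_\varepsilon^{1/2}$ and $\delta=\min\{\frac1{12},\eta_{1/12}\}$.

The idea behind Theorem \ref{thm:large} is as follows. Suppose that $h_2(K)$ is substantially larger than $D_K^{1/3}$, and choose ideals $\fa,\fb$ of norm about $D_K^{1/6}$ at random. By the pigeonhole principle, $\fa^{-2}$ and $\fb^{-2}$ contain many small elements. The ideal $(\fa\fb)^{-2}$ contains so many that, by \eqref{eq:RR}, its dual does too. Few small elements of the dual vanish at a further random prime $\fp$ of norm $p$. By \eqref{eq:RR} again, allowing a simple pole at $\fp$ then produces few new small elements. If a double pole is allowed, the polar parts can therefore occupy only about $p$ of the $p^2$ available classes. But these polar parts include sums of products of small elements, and this conflicts with the following sum-product estimate. A bar denotes reduction modulo $p$.

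\begin{prop}\label{prop:sp}
Let $p$ be a prime, let $k\geq1$ be an integer, and let $M\geq1$. Suppose that $A\subset(\Zpp)^\times$ and $B=-B\subset\Zpp$ satisfy
\[
\#\overline A\geq p^{1/k},\qquad \#\overline B\geq p/M,\qquad \#(AB+AB)\leq Mp.
\]
Then $p\leq M^{33k^4}$.
\end{prop}

\section{Previous results}
The table lists some pointwise bounds $h_2(K)=O_{n,\varepsilon}(D_K^{\Delta+\varepsilon})$. In each of them the degree is fixed.

\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|l|}
\hline
\textbf{Source} & $\Delta$ & $n$ & \textbf{Hypotheses}\\ \hline
Gauss & $0$ & $2$ & \\ \hline
\cite{EV07} & $\frac12-\frac1{4(n-1)}$ & $\geq2$ & GRH\\ \hline
\cite{BSTTTZ20} & $0.2784\ldots$ & $3,4$ & \\ \hline
\cite{BSTTTZ20} & $\frac12-\frac1{2n}$ & $\geq5$ & \\ \hline
\cite{ST21} & $\frac14$ & $\geq2$ & conjectures on $L$-functions\\ \hline
\cite{KW22} & $0$ & $2^r$ & $K/\mathbb Q$ Galois\\ \hline
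\cite{Bon25} & $\frac12-\frac{15}{28n}+\frac3{28n(n-1)}$ & $\geq5$ & \\ \hline
\end{tabular}
\end{center}

Bounds of Salberger and of Bonolis that depend on the shape of $\OO$ are discussed in \cite[Section 3]{Bon25}. The closest precedent for Theorem \ref{thm:small} is the bound for curves over finite fields in \cite[Section 7]{BSTTTZ20}, which is independent of the gonality and also rests on Riemann--Roch.

The use of small primes in the Arakelov class group goes back to Ellenberg and Venkatesh \cite{EV07}, and Heath-Brown \cite{HB24} extended it to composite ideals. Our Lemma \ref{lem:pigeon} is a version of their argument that allows multiplicities. Frei, Sofos and Widmer \cite{FSW26} have already applied zero-free half-planes to torsion in class groups. Sum-product theorems modulo prime powers are due to Bourgain \cite{Bou08}; we prove Proposition \ref{prop:sp} directly because we need its dependence on $k$.

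\subsection{Some applications of Theorem \ref{thm:large}}
Here are two families of unbounded degree in which the factor $C_\varepsilon^n$ can be dropped.

\begin{cor}
Let $F$ be a number field with $\rd_F\geq R_\varepsilon$. Then $h_2(K)\leq D_K^{1/3+\varepsilon}$ for every finite extension $K/F$. If $K/F$ is unramified, the $2$-rank of $\Cl(K)$ is at most $(\frac13+\varepsilon)[K:F]\log_2D_F$.
\end{cor}
\begin{proof}
We have $\rd_K\geq\rd_F$, with equality when $K/F$ is unramified.
\end{proof}

\begin{cor}
As $K$ ranges over all finite abelian extensions of $\mathbb Q$, we have $h_2(K)=O_\varepsilon(D_K^{1/3+\varepsilon})$.
\end{cor}
\begin{proof}
Let $f$ be the conductor of $K$. If $q^e\,\|\,f$ with $e\geq1$, the characters of $K$ whose conductor is not divisible by $q^e$ form a proper subgroup. The conductor-discriminant formula then gives $\rd_K\geq f^{1/2}$. Hence only finitely many abelian fields have $\rd_K<R_\varepsilon$.
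\end{proof}

\begin{rem}\label{rem:sharp}
A standard construction shows that the exponent in the first bound of Theorem \ref{thm:main} cannot be arbitrarily small. By the Golod--Shafarevich theorem, some real quadratic field $F_0$ has an infinite tower of unramified, totally real extensions $F$ in which $3$ splits completely. Let $m=[F:\mathbb Q]$ and $K=F(\sqrt{-3})$. Then $K/F$ is ramified at $2m$ places, and the unit group of $F$ has $2$-rank $m$. Genus theory gives $h_2(K)\geq2^{m-1}$, whereas $D_K=(3D_{F_0})^m$.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}
\subsection{Some lemmas}
The first lemma uses Banaszczyk's method for Gaussian tails \cite{Ban93}. Put $c_n=(1-0.18^n)^{-1}$.

\begin{lem}\label{lem:theta}
Every lattice $\Lambda$ satisfies
\[
\theta(\Lambda)\leq c_n\max\{1,e^{\deg\Lambda}\}\qquad\text{and}\qquad\theta(\Lambda)\leq c_n\bigl(e^g+e^{\deg\Lambda-g}\bigr).
\]
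\end{lem}
\begin{proof}
For $0<s\leq1$ we have $\theta(s^{-1}\Lambda^*)\leq\theta(\Lambda^*)$, so \eqref{eq:RR} gives
\begin{equation}\label{eq:scale}
\theta(s\Lambda)\leq s^{-n}\theta(\Lambda).
\end{equation}
Suppose that $\deg\Lambda\leq0$. Every nonzero $v\in\Lambda$ has $N(v)\geq1$, and hence $\|v\|^2\geq n$. With $s^2=1/(2\pi)$ we obtain
\[
\theta(\Lambda)-1\leq e^{-\pi(1-s^2)n}\theta(s\Lambda)\leq\bigl(e^{-\pi}\sqrt{2\pi e}\bigr)^n\theta(\Lambda)\leq0.18^n\theta(\Lambda).
\]
Thus $\theta(\Lambda)\leq c_n$. A lattice of positive degree has the form $s\Lambda_0$ with $\deg\Lambda_0=0$ and $s<1$, so \eqref{eq:scale} completes the proof of the first bound. For the second, apply the first to $\Lambda^*$ and use \eqref{eq:RR}.
\end{proof}

For a fractional ideal $I$, let $\BB(I,R)=\{\alpha\in I:|\alpha_\sigma|\leq R\text{ for all }\sigma\}$.

\begin{lem}\label{lem:box}
Let $J\subset I$ be nonzero fractional ideals.
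\begin{itemize}
\item[$i)$] For $1\leq R\leq4$ we have $\log\#\BB(I,R)=\ell(I)+O(n)$.
\item[$ii)$] For $1\leq R\leq2$, the image of $\BB(I,R)$ in $I/J$ has cardinality $e^{\ell(I)-\ell(J)+O(n)}$.
\end{itemize}
\end{lem}
\begin{proof}
Clearly $\#\BB(I,R)\leq e^{\pi nR^2}\theta(I)$. Conversely, tile each real factor of $\KR$ by intervals, and each complex factor by squares, of side $\frac12$. By taking differences, each product cell contains at most $\#\BB(I,1)$ points of $I$. The sum over the cells of the supremum of $e^{-\pi\|x\|^2}$ factors over the places, and so is $e^{O(n)}$. Hence $\theta(I)\leq e^{O(n)}\#\BB(I,1)$, which proves $(i)$.

If $m$ is the cardinality in $(ii)$, then
\[
\#\BB(I,R)\leq m\,\#\BB(J,2R)\qquad\text{and}\qquad m\,\#\BB(J,R)\leq\#\BB(I,2R).
\]
So $(ii)$ follows from $(i)$.
\end{proof}

Let $\kappa_K$ be the residue of $\zeta_K$ at $s=1$.

\begin{lem}\label{lem:pigeon}
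Let $\mathcal S$ be a set of nonzero integral ideals of norm at most $e^g$, and suppose that $\ell(\fa^{-2})\leq T$ for all $\fa\in\mathcal S$. Then
\[
h_2(K)\,\#\mathcal S\leq(2g+n)\,\kappa_K\,e^{g+T+O(n)}.
\]
\end{lem}
\begin{proof}
Give $\KR^\times$ the Haar measure $dx/N(x)$. The set $U=\{x:1\leq|x_\sigma|\leq2\text{ for all }\sigma\}$ has measure at least $1$. Choose an ideal $J_C$ in each class $C\in\Cl(K)^2$. For $\fa\in\mathcal S$, write $\fa^{-2}=\alpha_\fa J_C$, where $C$ is the class of $\fa^{-2}$. The map
\[
\Psi:\mathcal S\times U\longrightarrow\Cl(K)^2\times(\KR^\times/\OO^\times),\qquad(\fa,x)\longmapsto(C,x\alpha_\fa),
\]
locally preserves measure.

Suppose that $\Psi(\fa',x')=\Psi(\fa,x)$. Then $x'\fa'^{-2}=x\fa^{-2}$. Since $1\in\fa'^{-2}$, the element $\beta=x'/x$ lies in $\BB(\fa^{-2},2)$. It determines $(\fa',x')$, because $x'=\beta x$ and $\fa'^2=\beta\fa^2$. By Lemma \ref{lem:box}, the fibres of $\Psi$ therefore have at most $e^{T+O(n)}$ elements.

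For fixed $C$, the number
\[
\log N(x\alpha_\fa)=\log N(x)-2\log N\fa-\log NJ_C
\]
lies in a fixed interval of length $2g+n$. The part of $\KR^\times/\OO^\times$ on which $\log N$ lies in a given unit interval has measure $2^{r_1}(2\pi)^{r_2}\mathrm{Reg}_K/w_K$, where $w_K$ is the number of roots of unity in $K$. By the class number formula this equals $\kappa_Ke^g/\#\Cl(K)$. There are $\#\Cl(K)/h_2(K)$ classes $C$, so the image of $\Psi$ has measure at most $(2g+n)\kappa_Ke^g/h_2(K)$. Multiplying by the bound for the fibres proves the lemma.
\end{proof}

\subsection{Counting squares: proof of Theorem \ref{thm:small}}
The group
\[
\Sel(K)=\{\alpha\in K^\times:\alpha\OO\text{ is the square of a fractional ideal}\}/K^{\times2}
\]
is an extension of $\Cl(K)[2]$ by $\OO^\times/\OO^{\times2}$, so it has order $2^{r_1+r_2}h_2(K)$. Define $s>0$ by $s^{-n}=3e^g$, and put
\[
f(z)=\exp\Bigl(-\pi s^2\sum_\sigma|z_\sigma|\Bigr)\qquad(z\in\KR).
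\]
We estimate the sum of $f$ over $\OO$ from both sides.

Let $\alpha$ represent a class in $\Sel(K)$, with $\alpha\OO=\fc^2$. Let $|\alpha|^{1/2}\in\KR^\times$ have coordinates $|\alpha_\sigma|^{1/2}$. The lattice $s|\alpha|^{1/2}\fc^{-1}$ has degree $g+\log3$, so \eqref{eq:RR} gives
\[
\sum_{0\neq\gamma\in\fc^{-1}}f(\alpha\gamma^2)=\theta\bigl(s|\alpha|^{1/2}\fc^{-1}\bigr)-1\geq2.
\]
The elements $\alpha\gamma^2$ lie in $\OO$, each occurs twice, and different classes give different elements. Hence
\begin{equation}\label{eq:sel}
\#\Sel(K)\leq\sum_{\beta\in\OO}f(\beta).
\end{equation}

For $a>0$, the function $u\mapsto e^{-a\sqrt u}$ is the Laplace transform of a probability measure on $(0,\infty)$. Applying this at each place gives a random element $x\in\KR^\times$ such that $f(z)=\mathbb E\,e^{-\pi\|xz\|^2}$ for all $z$. Integrating over $z$, we find
\[
\mathbb E\,N(x)^{-1}=\int_{\KR}f(z)\,dz=s^{-2n}(2/\pi)^{r_1}\pi^{-r_2}\leq9e^{2g}(2/\pi)^n.
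\]
By \eqref{eq:sel} and Lemma \ref{lem:theta},
\[
\#\Sel(K)\leq\mathbb E\,\theta(x\OO)\leq c_n\bigl(e^g+e^{-g}\,\mathbb E\,N(x)^{-1}\bigr)\leq c_n\bigl(1+9(2/\pi)^n\bigr)e^g.
\]
For $n\geq3$ the coefficient of $e^g$ is less than $3.4$, which gives the first bound. Moreover $m=r_1+r_2\geq\max\{2,n/2\}$, so $3.4\cdot2^{-m}\leq0.85^{m/2}\leq0.85^{n/4}$. This gives the second.

Finally let $n=2$, and let $\omega$ be the number of prime factors of $D_K$. Then $D_K\geq3\cdot4^{\omega-1}$, and genus theory gives $h_2(K)\leq2^{\omega-1}\leq(D_K/3)^{1/2}$. Both bounds follow. \qed

\subsection{Random ideals: proof of Theorem \ref{thm:large}}
Put
\[
\lambda=\frac gn=\frac12\log\rd_K,\qquad k=\lfloor\lambda^{1/6}\rfloor,\qquad y=\frac g{3k},\qquad E=n\log\lambda.
\]
We assume that $\lambda$ exceeds a large absolute constant. The notation $o(\cdot)$ refers to $\lambda\to\infty$, uniformly in $K$. Each of $n$, $\log g$ and $\log k$ is at most $E$, and
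\begin{equation}\label{eq:sizes}
k\leq g^{1/6},\qquad y\geq\tfrac13g^{5/6},\qquad k^4E=o(y).
\end{equation}
Louboutin's bound $\kappa_K\leq(eg/(n-1))^{n-1}$ from \cite{Lou00} shows that $\kappa_K\leq e^{O(E)}$.

\subsubsection{The auxiliary primes}
Let $\PP$ be the set of prime ideals $\fp$ with $e^y\leq N\fp\leq2e^y$ whose residue degree and ramification index over $\mathbb Q$ both equal $1$.

\begin{lem}\label{lem:primes}
We have $\#\PP\geq e^{y-O(E)}$.
\end{lem}
\begin{proof}
Fix a smooth function $\phi\geq0$ of integral $1$ supported in $[1,2]$, and put $X=e^y$. The function $\zeta_K$ has $O(g+n\log(|t|+2))$ nontrivial zeros with imaginary part in $[t,t+1]$, and $\zeta_K'/\zeta_K(-\frac12+it)$ satisfies the same bound. The constants are absolute; see \cite[Sections 5 and 6]{LO77}. We apply Mellin inversion and move the contour to $\Re s=-\frac12$. The zero at $s=0$ contributes $O(n)$, and $n\leq g$. So Theorem \ref{thm:qrh} yields
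\[
\sum_{\fp}\sum_{m\geq1}\phi(N\fp^m/X)\log N\fp=X+O(gX^{31/32}).
\]
The terms for which $N\fp^m$ is not a prime number contribute $O(nX^{1/2})$. The remaining terms with $\fp\mid\mathfrak d$ contribute $O(g)$. By \eqref{eq:sizes} all these errors are $o(X)$, and hence $\#\PP\gg e^y/y$.
\end{proof}

The next lemma rests on the principle of Gallagher's larger sieve \cite{Gal71}.

\begin{lem}\label{lem:sieve}
Let $L$ be a nonzero fractional ideal with $\deg L\leq2g$. For all but a proportion $1/g$ of the primes $\fp\in\PP$ we have
\begin{equation}\label{eq:sieve}
\ell(\fp L)\leq\max\{0,\ell(L)-y\}+O(E).
\end{equation}
\end{lem}
\begin{proof}
If $0\neq\alpha\in\BB(L,1)$, then $\alpha L^{-1}$ is an integral ideal of norm at most $e^{2g}$. So $\alpha\in\fp L$ for at most $2g/y=6k$ primes $\fp\in\PP$. By Markov's inequality, all but a proportion $1/g$ of the primes in $\PP$ satisfy
\[
\#\BB(\fp L,1)\leq1+\frac{6kg}{\#\PP}\,\#\BB(L,1).
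\]
Now apply Lemmas \ref{lem:box} and \ref{lem:primes}.
\end{proof}

\subsubsection{Choosing the ideals}
Suppose, for a contradiction, that
\begin{equation}\label{eq:assume}
\log h_2(K)\geq\tfrac23g+3y=\Bigl(\frac13+\frac1{2k}\Bigr)\log D_K.
\end{equation}
Since $1/(2k)\leq(2\lambda)^{-1/6}$ for large $\lambda$, refuting \eqref{eq:assume} will prove the theorem.

Choose $\fp_1,\ldots,\fp_{2k}$ independently and uniformly from $\PP$, and put
\[
I_j=(\fp_1\cdots\fp_j)^{-2}\quad(0\leq j\leq k),\qquad J=(\fp_{k+1}\cdots\fp_{2k})^{-2}.
\]
Let $\fa$ be the product of $m\leq2k$ of these primes, with prescribed indices. Its norm is at most $(2e^y)^{2k}\leq e^g$, and each of its possible values arises from at most $m!\leq e^{O(kE)}$ ordered $m$-tuples. Lemmas \ref{lem:pigeon} and \ref{lem:primes}, together with \eqref{eq:assume}, give
\[
\mathbb P\bigl(\ell(\fa^{-2})\leq T\bigr)\leq\exp\bigl(T+\tfrac13g-3y-my+O(kE)\bigr).
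\]
For $T=my-\frac13g+2y$ this is $e^{-y+O(kE)}=o(1)$. Recall that $ky=g/3$. Taking $m=k$ and $m=2k$, we see that with probability $1-o(1)$,
\begin{equation}\label{eq:many}
\ell(I_k)>2y,\qquad\ell(J)>2y,\qquad\ell(I_kJ)>\tfrac13g+2y.
\end{equation}

For $1\leq j\leq k$, the three ideals
\begin{equation}\label{eq:three}
J,\qquad I_{j-1}^*,\qquad(I_{j-1}J)^*
\end{equation}
are independent of $\fp_j$ and have degree at most $2g$. By Lemma \ref{lem:sieve}, outside an event of probability at most $3k/g=o(1)$, the inequality \eqref{eq:sieve} holds for every $j$, with $\fp=\fp_j$ and with $L$ any of the ideals \eqref{eq:three}. The $2k$ primes are also distinct with probability $1-o(1)$. We fix a choice with all these properties.

We have $\deg(I_kJ)\leq4k(y+1)=\frac43g+4k$. So \eqref{eq:RR} and \eqref{eq:many} give
\[
\ell\bigl((I_kJ)^*\bigr)>2y-4k\geq y.
\]
Both $I_{j-1}^*$ and $(I_{j-1}J)^*$ contain $(I_kJ)^*$. Hence each ideal $L$ in \eqref{eq:three} has $\ell(L)\geq y$, and \eqref{eq:sieve} becomes
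\begin{equation}\label{eq:drop}
\ell(L)-\ell(\fp_jL)\geq y-O(E).
\end{equation}

\subsubsection{Simple and double poles}
By Lemma \ref{lem:theta} we have $\ell(I_0)=\ell(\OO)<1$, while $\ell(I_k)>2y$. So some $j$ with $1\leq j\leq k$ has $\ell(I_j)-\ell(I_{j-1})\geq(2y-1)/k$. Fix it, and write $I=I_{j-1}$, $\fp=\fp_j$ and $p=N\fp$. Then $y\leq\log p\leq y+1$, the ideals $I$ and $J$ are coprime to $\fp$, and $I_j=\fp^{-2}I$.

For every nonzero fractional ideal $H$, formula \eqref{eq:RR} gives
\begin{equation}\label{eq:pole}
\ell(\fp^{-1}H)-\ell(H)=\log p-\bigl(\ell(H^*)-\ell(\fp H^*)\bigr).
\end{equation}
The right side is always at most $\log p$. By \eqref{eq:drop}, it is $O(E)$ when $H=I$ or $H=IJ$. The case $H=I$ and the choice of $j$ give
\begin{equation}\label{eq:A}
\ell(\fp^{-2}I)-\ell(\fp^{-1}I)\geq2y/k-O(E).
\end{equation}
Adding \eqref{eq:pole} for $H=IJ$ and for $H=\fp^{-1}IJ$ gives
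\begin{equation}\label{eq:AB}
\ell(\fp^{-2}IJ)-\ell(IJ)\leq\log p+O(E).
\end{equation}

\subsubsection{Conclusion}
Since $\fp\in\PP$, the completion of $\OO$ at $\fp$ is $\mathbb Z_p$. Let $\rho$ denote reduction modulo $\fp^2$, from the $\fp$-integral elements of $K$ to $\Zpp$. Define
\[
A=\{\rho(p^2\alpha):\alpha\in\BB(\fp^{-2}I,1),\ \alpha\notin\fp^{-1}I\},\qquad B=\{\rho(\beta):\beta\in\BB(J,1)\}.
\]
Then $A$ consists of units and $B=-B$. We verify the hypotheses of Proposition \ref{prop:sp}, using Lemma \ref{lem:box}$(ii)$ each time.

The elements of $\overline A$ correspond to the nonzero classes of $\BB(\fp^{-2}I,1)$ modulo $\fp^{-1}I$. Since $E=o(y/k)$, the bound \eqref{eq:A} gives
\[
\#\overline A\geq e^{2y/k-O(E)}-1\geq p^{1/k}.
\]
The elements of $\overline B$ correspond to the classes of $\BB(J,1)$ modulo $\fp J$. So \eqref{eq:drop} with $L=J$ gives
\[
\#\overline B\geq pe^{-O(E)}.
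\]
Every element of $AB+AB$ has the form $\rho(p^2\gamma)$ with $\gamma\in\BB(\fp^{-2}IJ,2)$, and this residue depends only on $\gamma$ modulo $IJ$. So \eqref{eq:AB} gives
\[
\#(AB+AB)\leq pe^{O(E)}.
\]
Proposition \ref{prop:sp} now applies with $M=e^{O(E)}$, and yields $y\leq\log p=O(k^4E)$. This contradicts \eqref{eq:sizes} once $\lambda$ exceeds an absolute constant. \qed

\section{The sum-product estimate}
It remains to prove Proposition \ref{prop:sp}. As in Bourgain--Katz--Tao \cite{BKT04}, we study the multipliers $z$ for which $B+zB$ is small. A quotient set argument, as in Glibichuk--Konyagin \cite{GK07}, shows that they cover every residue modulo $p$. We then use the fact that $\Zpp\to\mathbb F_p$ has no additive section.

We need the Pl\"unnecke--Ruzsa inequality for different summands \cite{Ruz89}: finite nonempty subsets $X,Y_1,\ldots,Y_m$ of an abelian group satisfy
\begin{equation}\label{eq:PR}
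\#(Y_1+\cdots+Y_m)\leq\#X\prod_{i=1}^m\frac{\#(X+Y_i)}{\#X}.
\end{equation}

\subsection{Multipliers}
After dividing $A$ by one of its elements, we may assume that $1\in A$. Then $p/M\leq\#B\leq Mp$. For $z\in\Zpp$ and $j\geq2$, put
\[
\mu(z)=\frac{\#(B+zB)}{\#B},\qquad Z_j=\{z:\mu(z)\leq M^j\}.
\]

\begin{lem}\label{lem:rules}
We have $A\subset Z_2$ and $Z_i\pm Z_j\subset Z_{i+j+2}$. If $z\in Z_i$ is a unit, then $z^{\pm1}Z_j\subset Z_{i+j}$.
\end{lem}
\begin{proof}
For $a\in A$ we have $B+aB\subset AB+AB$, so $\mu(a)\leq M^2$. Since $B=-B$, we have $\mu(-z)=\mu(z)$. Inequality \eqref{eq:PR} with $X=B$ and summands $B,zB,z'B$ gives
\[
\mu(z+z')\leq\mu(1)\mu(z)\mu(z').
\]
If $z$ is a unit, then $\mu(z^{-1})=\mu(z)$. In that case \eqref{eq:PR} with $X=zB$ and summands $B,zz'B$ gives $\mu(zz')\leq\mu(z)\mu(z')$.
\end{proof}

\begin{lem}\label{lem:onto}
We have $\overline Z_{12k^4}=\mathbb F_p$.
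\end{lem}
\begin{proof}
For $j\geq2$ the set $\overline Z_j$ contains $\overline A$, so it has at least two elements. Put
\[
Q_j=\Bigl\{\frac{a-b}{c-d}:a,b,c,d\in\overline Z_j,\ c\neq d\Bigr\}.
\]
By Lemma \ref{lem:rules}, $Q_j\subset\overline Z_{4j+4}$.

Suppose that $Q_j\neq\mathbb F_p$. Since $0\in Q_j$, there is $\xi\notin Q_j$ with $\xi-1\in Q_j$. Then $\xi$ is a nonzero element of $\overline Z_{4j+8}$. The elements $a+\xi b$ with $a,b\in\overline Z_j$ are pairwise distinct, because a coincidence would put $\xi$ in $Q_j$. They lie in $\overline Z_{6j+10}\subset\overline Z_{11j}$. Thus
\[
Q_j\neq\mathbb F_p\quad\Longrightarrow\quad\#\overline Z_{11j}\geq(\#\overline Z_j)^2.
\]
Since $\#\overline Z_2\geq p^{1/k}$, there is a least $i\geq0$ such that $Q_j=\mathbb F_p$ for $j=2\cdot11^i$, and it satisfies $p^{2^i/k}\leq p$. Hence $2^i\leq k$ and $j\leq2k^4$, so $4j+4\leq12k^4$.
\end{proof}

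\subsection{Proof of Proposition \ref{prop:sp}}
By Lemma \ref{lem:onto}, each $u\in\mathbb F_p$ has a lift $s(u)\in Z_{12k^4}$. The elements
\[
w_u=s(u+1)-s(u)-1\qquad(u\in\mathbb F_p)
\]
are multiples of $p$, and they lie in $Z_{30k^4}$ by Lemma \ref{lem:rules}. Their sum is $-p\neq0$, so one of them, say $w$, is nonzero.

The set $wB$ consists of exactly $\#\overline B$ multiples of $p$. Its translates by elements of $B$ in different classes modulo $p$ are disjoint. Therefore
\[
\frac{p^2}{M^2}\leq(\#\overline B)^2\leq\#(B+wB)\leq M^{30k^4}\#B\leq M^{30k^4+1}p,
\]
and so $p\leq M^{33k^4}$. \qed

\end{document}
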